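# Bundling along separators: polynomial-time approximation schemes for capacitated problems in planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time approximation scheme (PTAS) for capacitated $k$-median and capacitated facility location in edge-weighted planar graphs. Capacities are hard and non-uniform, and no constraint is violated. Previously, only quasi-polynomial schemes were known. For planar vehicle routing with arbitrary unsplittable demands, we obtain cost $(1+\varepsilon)\mathrm{OPT}$ with capacity $1+\varepsilon$, and a $(2+\varepsilon)$-approximation with exact capacity. The main step bundles the traffic crossing a separator. The routing results also use the clustering of small demands of Grandoni, Mathieu and Zhou.

## 1. Introduction

In *capacitated $k$-median* we are given clients, facilities with capacities $u_i$, and an integer $k$. We must open at most $k$ facilities and assign every client to an open facility, with at most $u_i$ clients at facility $i$. The goal is to minimize the total assignment distance. *Capacitated facility location* has opening costs in place of the bound $k$.

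In *unsplittable capacitated vehicle routing* (CVRP) we are given a depot and terminals with demands in $(0,1]$. We seek tours through the depot, each of load at most 1, such that every terminal is served by a single tour. The goal is to minimize total length.

### Previous results

**Clustering.** Cohen-Addad [8] gave a PTAS for capacitated $k$-median in the Euclidean plane. For planar graphs, Cohen-Addad, Le, Pilipczuk and Pilipczuk [9] gave quasi-polynomial schemes by embedding into graphs of polylogarithmic treewidth. The treewidth was reduced to $O(\varepsilon^{-1}\log^3 n)$ by Chang et al. [6] and to $O(\varepsilon^{-1}\log n)$ by Le [12]. With the standard dynamic program, Le's embedding gives time $n^{O(\log n/\varepsilon)}$.

Cheng, Mo and Ding [7] note that only quasi-polynomial schemes are known for planar capacitated $k$-median. To my knowledge, the best polynomial-time ratio without violations is the general-metric bound $O(\log k)$ [2].

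**Routing.** In planar graphs, unit-demand CVRP has a PTAS for constant capacity [3] and a quasi-polynomial scheme for arbitrary capacity [9]. The Euclidean problem recently received a PTAS [10], following work of Sitters [13]. For unsplittable demands, the ratio $2+\varepsilon$ is known in the Euclidean plane [11]. In planar graphs, the best ratio I know of is Wang's $5/2$ for general metrics [15].

### New results

All graphs have nonnegative rational edge lengths. The cost guarantees hold with probability at least $1/2$, which can be amplified by repetition. Running times omit a factor polynomial in the input length.

**Theorem 1.** Capacitated $k$-median and capacitated facility location in planar graphs, with hard non-uniform capacities, have a randomized $(1+\varepsilon)$-approximation running in time $n^{O(1/\varepsilon)}$. This remains true with opening costs, a bound $k$, and a bound on the number of unserved clients all present together.

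**Theorem 2.** For every fixed $\varepsilon>0$, a randomized polynomial-time algorithm for unsplittable CVRP in planar graphs finds tours of load at most $1+\varepsilon$ and total length at most $(1+\varepsilon)\mathrm{OPT}$. Here $\mathrm{OPT}$ is the optimum for capacity 1. Consequently, there is a $(2+\varepsilon)$-approximation with no capacity violation.

Neither relaxation in the first statement of Theorem 2 can be dropped. With exact capacity, any ratio below $3/2$ is NP-hard, by bin packing. Achieving cost at most $\mathrm{OPT}$ is NP-hard, by planar TSP. I do not obtain an exact-capacity PTAS for *unit-demand* planar CVRP, which remains open.

### The idea

Grandoni, Mathieu and Zhou [11] walk along a tour and gather consecutive small demands into clusters of a fixed size. They move each cluster to a centre and handle the one leftover cluster separately. What remains has few enough types to enumerate.

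Our obstacle is that a separator has $\Theta(\log n)$ portals, and the dynamic program must record the traffic through each. Even with only $\mathrm{polylog}(n)$ values per portal, there would be $n^{\Theta(\log\log n)}$ states. We instead walk along the portals and gather the crossing units into bundles, a step that resembles the clustering of [11]. This leaves $O(1)$ bits per portal (Section 3).

Bundling is cheap only if consecutive portals are close and have comparable scales, which a treewidth bound does not guarantee. Section 4 constructs separators with this property. Section 6 uses the clustering of [11] to reduce vehicle routing to a constant number of commodities.

The recursion on random balanced cuts follows the pattern of [6, 9, 12]. Rounding portal traffic also appears in the Euclidean schemes [8, 13]. No theorem from these papers is used.

## 2. A common generalization

Fix a constant number of *colours*, some of which are *tour colours*, and a constant number of *counters*. Hidden constants may depend on these numbers. An instance of the **network problem** consists of:

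- a connected planar graph $G$ with shortest-path metric $d$;
- a price $\alpha_c\in[1/n,1]$ for each colour $c$, and an upper bound for each counter;
- *sites* placed at vertices, possibly several per vertex, one of which is the root $o$;
- a list of *options* for each site.

An option specifies an in-degree and an out-degree in each colour, a nonnegative cost, and a nonnegative integer contribution to each counter. In every option, the in-degrees and the out-degrees in the tour colours have the same sum. The parameter $n\ge2$ bounds $|V(G)|$, the numbers of sites and options, and all degrees and contributions.

A *solution* chooses one option per site and a multiset of coloured arcs between sites with the specified degrees. Loops are allowed. The counter bounds must hold, and every tour-coloured arc must be connected to $o$ through tour-coloured arcs. The cost is the sum of the option costs, plus $\alpha_c\,d(u,v)$ for each arc $(u,v)$ of colour $c$. Every solution has at most $F=O(n^2)$ arcs.

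**Theorem 3.** The network problem has a randomized $(1+\varepsilon)$-approximation running in time $n^{O(1/\varepsilon)}$.

*Proof of Theorem 1.* Use one colour, of price 1, which is not a tour colour. A client either has out-degree 1, or has degree 0 and adds 1 to the counter of unserved clients. A facility is either closed, with degree 0, or open, with any in-degree up to the smaller of its capacity and the number of clients. An open facility pays its opening cost and adds 1 to a counter bounded by $k$. ∎

We deduce Theorem 3 from the following statement, in which $n$ need not bound the size of the graph.

**Proposition 4.** Suppose the graph is a simple plane triangulation $H$ with $N$ vertices, unit edge lengths and maximum degree at most 9. In time $n^{O(1/\varepsilon)}N^{O(1)}$ one can find a solution of expected cost at most $(1+\varepsilon)\mathrm{OPT}+O(n^6)$.

*Proof of Theorem 3.* Assume $\varepsilon$ is small. Guess $\Delta\in[\mathrm{OPT},2\,\mathrm{OPT}]$ by trying powers of two. If $\mathrm{OPT}=0$, use a $\Delta$ below every positive solution cost. Put $u=\varepsilon\Delta/n^6$ and divide all option costs by $u$.

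Split vertices using zero-length edges until $G$ has maximum degree 3. Replace each edge of length $x$ by a path of $2+\lceil\min(x,10n\Delta)/u\rceil$ unit edges.

Next fill each face, with boundary walk of length $m$, by $m$ concentric rings of $m$ new vertices. Treat the boundary walk as ring 0, and join position $j$ of each ring to positions $j$ and $j+1$ of the next. Triangulate the innermost ring in a zigzag.

Filling preserves distances between old vertices. Indeed, a path through the face that reaches the innermost ring is longer than the whole boundary walk, and any other path projects onto the boundary. The resulting triangulation $H$ has degree at most 9 and size $N=(n/\varepsilon)^{O(1)}$.

The new optimum is at most $\mathrm{OPT}/u+O(nF)$. Apply Proposition 4, and apply Markov's inequality to the excess over the new optimum. With probability at least $1/2$, the cost is at most $(\mathrm{OPT}+O(\varepsilon\Delta))/u$. Since prices are at least $1/n$, no arc of such a solution is routed through a truncated edge. Its cost in $G$ is therefore at most $\mathrm{OPT}+O(\varepsilon\Delta)$. Rescale $\varepsilon$. ∎

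In Sections 3–5, $H=(V,E)$ is as in Proposition 4, $d$ is its metric, and $B(v,\rho)$ denotes a closed ball.

## 3. Bundling

A **chain** is a sequence $(c_1,r_1),\dots,(c_\ell,r_\ell)$ of vertices $c_j$ and integers $1\le r_j\le 8N$ such that
$$r_j/8\le r_{j+1}\le 8r_j,\qquad d(c_j,c_{j+1})\le 9r_j .$$

A vector $a\in\{0,\dots,F\}^\ell$ is **bundled** if there are a power of two $A\in[1,16FN]$ and integers $b_j\ge0$ such that
$$a_j=b_j\left\lceil \frac{A}{\ell r_j}\right\rceil\quad(j<\ell),\qquad \sum_{j<\ell}b_j\le 9\ell .$$
The last coordinate is unrestricted.

**Lemma 5.** Place at most $F$ pebbles on a chain, with $a_j$ at position $j$. They can be moved a total distance of at most $18\sum_j a_jr_j$ so that the vector of counts becomes bundled.

*Proof.* Assume there is at least one pebble. Let $A$ be the least power of two with $A\ge\sum_j a_jr_j$. Put $\theta=A/\ell$ and $g_j=\lceil\theta/r_j\rceil$.

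Walk along the chain. At position $j<\ell$, pick up its pebbles and put down as many full bundles of $g_j$ pebbles as possible. At position $\ell$, put down everything.

We carry $z_j\le g_j-1<\theta/r_j$ pebbles from $j$ to $j+1$. The total movement is thus at most $9\theta\ell=9A$. With $z_0=0$, the number of bundles left at $j$ is at most
$$(z_{j-1}+a_j)\,r_j/\theta\le 8+a_jr_j/\theta .$$
These bounds sum to at most $9\ell$. ∎

## 4. Separators that follow a chain

Let $\mu$ be a probability distribution on $V$. A vertex set is *heavy* if its weight exceeds $1/2$. A set $X$ is *balanced* if $H-X$ has no heavy component.

We use one standard fact, the Lipton–Tarjan lemma in the form given by Thorup [14]. For every rooted spanning tree of a vertex-weighted planar graph, one can find in polynomial time three root paths whose union is balanced. The next lemma is a variant of the usual planar separator argument.

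**Lemma 6.** Give the edges of $H$ auxiliary lengths in $[0,1]$. Suppose every vertex is within auxiliary distance $R\ge 1$ of a set $Z$. In polynomial time one can find at most seven walks, of total auxiliary length $O(R\sqrt{|Z|})$, whose vertices form a balanced set.

*Proof.* Take a shortest-path forest rooted at $Z$ and call its trees *cells*. Contract the cells and run breadth-first search from one of them. Let $g(v)$ be the layer of the cell containing $v$. Let $n_j$ be the number of cells in layer $j$, with $n_j=0$ for $j<0$.

The cells and the search tree together give a spanning tree of $H$, rooted at a vertex $v_0$ in layer 0. Along a root path, $g$ is nondecreasing, and each layer contributes length at most $2R+1$.

*Claim.* For $j\ge1$ and each component $K$ of $H[g>j]$, there is a cycle $C(K)$ in layer $j$, of length at most $(2R+1)n_j$, that separates $K$ from $H[g<j]$.

Consider the faces incident with $K$, and the edges lying on exactly one such face. These edges form a subgraph with even degrees. Their ends are outside $K$ and adjacent to $K$, so they lie in layer $j$. A generic curve from $v_0$ to $K$ crosses this subgraph an odd number of times.

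Extend the cells of layer $j$ to a maximal spanning forest of $H[g=j]$. The even subgraph is a sum modulo 2 of fundamental cycles, so one of them is crossed an odd number of times. This cycle has the stated length. It separates $K$ from $H[g<j]$ because both are connected and disjoint from it. This proves the claim.

Let $j^*$ be the largest $j$ such that $H[g\ge j]$ has a heavy component, and put $b=\lceil\sqrt{|Z|}\rceil$. Choose $j_0\in[j^*-b,j^*-1]$ and $j_1\in[j^*+1,j^*+b]$ with $n_{j_0},n_{j_1}\le b$. Let $K_0$ be the heavy component of $H[g>j_0]$, and let $P_1,P_2,P_3$ be root paths whose union is balanced. Output:

- the parts of $P_1,P_2,P_3$ in layers $j_0,\dots,j_1$;
- the cycle $C(K_0)$, if $j_0\ge1$;
- the cycle $C(K_a)$ for each $P_a$ that ends in a component $K_a$ of $H[g>j_1]$.

Their total length is $O(Rb)$. Suppose a heavy component $Y$ remains. It meets $K_0$, so it has no vertex below layer $j_0$. It also meets some $P_a$, necessarily inside $K_a$. Hence it has no vertex below layer $j_1$, contradicting the choice of $j^*$. ∎

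A **chain separator** consists of a chain, a balanced set $\Sigma$, and a position $j(z)$ for each $z\in\Sigma$ such that $d(z,c_{j(z)})\le 9r_{j(z)}$. Define
$$\mathrm{toll}(z)=r_{j(z)}-1\quad (z\in\Sigma),\qquad \mathrm{toll}(z)=0\quad(z\notin\Sigma).$$

**Lemma 7.** Let $p\ge\max(2,\log N)$ be an integer and let $f$ be a probability distribution on $V$. In polynomial time one can find a chain separator with $\ell=O(p)$ and $\sum_z f(z)\,\mathrm{toll}(z)=O(1/p)$.

*Proof.* Put $t=p^2$ and $w=t(f+\mu)/2$, so that $w(V)=t$. It suffices to achieve $\sum_z w(z)\,\mathrm{toll}(z)=O(p)$.

We will define auxiliary lengths under which a walk of length less than 1 needs one chain position and $O(1)$ weighted toll. We will then apply Lemma 6 with $|Z|=O(t)$.

**Step 1: centres.** For each $v$, take the least integer $\rho_v\ge0$ with $w(B(v,\rho_v))\ge1$. Select disjoint balls greedily in order of increasing radius, and let $S$ be the set of their centres. Then $1\le|S|\le t$, and $h(v):=d(v,S)\le2\rho_v$. Hence
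$$w(B(v,\rho))<1\quad\text{whenever }2\rho<h(v).\tag{1}$$

**Step 2: levels.** Put $S_0=S$. For $i\ge1$, let $S_i$ be a maximal subset of $S_{i-1}$ with pairwise distances greater than $8^i$. Then
$$h(v)\le d(v,S_i)\le h(v)+2\cdot8^i .$$

Put $\tau_0=0$. For $i\ge1$, choose an integer $\tau_i\in[3\cdot8^i,4\cdot8^i)$ minimizing $w(W_i)$, where
$$L_i=\{v:d(v,S_i)\le\tau_i\},\qquad W_i=\{v:d(v,S_i)=\tau_i\}.$$
The $8^i$ candidates for $W_i$ are disjoint subsets of $\{8^i\le h<4\cdot8^i\}$, and these ranges are disjoint for different $i$. Therefore
$$\sum_{i\ge1}8^i\,w(W_i)\le t.\tag{2}$$

Every vertex in or adjacent to $L_i$ has $h\le4\cdot8^i$, so it lies in $L_{i+1}\setminus W_{i+1}$. Define the *level* of $v$ as the least $i$ with $v\in L_i$. We have:

- Every vertex of $W_i$ has level $i$.
- An edge between different levels joins $W_i$ to level $i+1$, for some $i$.
- A vertex of level $i\ge1$ has $h\ge8^{i-1}$. In particular, $8^i\le8N$.

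Partition $L_i$ into *classes* according to the nearest point of $S_i$, breaking ties by a fixed order. Each class is connected.

**Step 3: contours.** For $i\ge1$, an *$i$-contour* is a pair $C=(L,K)$, where $L$ is a component of $H[L_i]$ and $K$ is a component of $H-L$.

Both $K$ and $V\setminus K$ are connected, so the edges between them form a simple cycle in the dual graph. Each of these *cut edges* joins $L\cap W_i$ to level $i+1$, and it determines its contour. The dual is cubic, so different contours give disjoint closed curves.

Consecutive cut edges share a triangle. Their ends in $L$ therefore trace a closed walk in $W_i$, which we call the *rim* of $C$. A *switch* is a step of the rim between different classes. Let $\sigma(C)$ be the number of switches. We claim that
$$\sum_C(\sigma(C)-2)^+=O(t).\tag{3}$$

Fix $i$ and $L$, and suppose $L$ has $q$ classes. If $q=1$, there are no switches. Otherwise, in $H[L]$ keep only the edges between classes and a spanning tree of each class. Contract those trees. This gives a connected loopless plane multigraph with $q$ vertices. All its faces have length at least 2, and Euler's formula gives
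$$\sum_{\text{faces}}(\text{length}-2)=2q-4 .$$
Each $K$ lies in one face, and each of its switches uses its own edge-side of that face. Since $x\mapsto(x-2)^+$ is superadditive on nonnegative numbers, the contours of $L$ contribute at most $2q$ to (3).

If $q\ge2$, each point of $S_i\cap L$ has a partner in $S_i$ within distance $2\tau_i+1\le8^{i+1}$. Among points with partners, those that survive in $S_{i+2}$ have distinct partners, and none of those partners survives. So at most $2(|S_i|-|S_{i+2}|)$ points of $S_i$ have partners. This sums to at most $4t$ over all $i$, proving (3).

**Step 4: auxiliary lengths.** Put $W=\bigcup_{i\ge0}W_i$, and put $x(v)=8^iw(v)$ for $v\in W_i$ with $i\ge1$. Define
$$\lambda(uv)=\begin{cases}\min(1,\,x(u)+x(v))&\text{if }u,v\in W_i,\ i\ge1,\text{ lie in the same class of }L_i,\\ \min(1,\,64/8^i)&\text{if }u,v\notin W\text{ have level }i,\\ 1&\text{otherwise.}\end{cases}$$

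Let $x(C)$ be the sum, over the cut edges of $C$, of the value of $x$ at the end on the rim. By (2) and the degree bound, $\sum_Cx(C)\le9t$. The rim of $C$ has $\lambda$-length at most $2x(C)+\sigma(C)$.

Call $C$ *short* if $x(C)\le1$ and $\sigma(C)\le2$, and *long* otherwise. For a long contour,
$$1+2x(C)+\sigma(C)=O\big(x(C)+(\sigma(C)-2)^+\big).$$
Thus the number of long rims and their total length are both $O(t)$. Choose a set $Z\supseteq S$ of size $O(t)$ such that every vertex on a long rim is within $\lambda$-distance 2 of $Z$.

The *cap* of a short contour $(L,K)$ is whichever of $K$ and $V\setminus K$ has smaller $\mu$-weight. In a tie, take the side missing a fixed vertex. No two caps cover $V$. Since contours are disjoint curves, any two caps are therefore nested or disjoint.

Let $\lambda'$ equal $\lambda$, except that it is 0 on edges with both ends in one cap. Edges leaving a maximal cap still have length 1.

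*Every vertex $v$ is within $\lambda'$-distance $O(1)$ of $Z$.* To see this, first suppose $v$ lies in no cap and has level $i\ge1$. Follow a $d$-shortest path from $v$ to $S_i$ up to its first vertex $u\in L_{i-1}$. This subpath has fewer than $4\cdot8^i$ edges, and its interior vertices have level $i$ and avoid $W$. Its $\lambda$-length is therefore at most 258.

If $i=1$, then $u\in S$. Otherwise $u$ lies on the rim of an $(i-1)$-contour $(L,K)$ with $v\in K$. If that contour is long, $u$ is within distance 2 of $Z$. If it is short, its cap is $V\setminus K$, because $v$ lies in no cap. This cap is connected and contains both $u$ and a point of $S$, so $u$ is at $\lambda'$-distance 0 from $Z$.

Now suppose $v$ lies in a maximal cap. It is within $\lambda'$-distance 1 of the outer end of an edge leaving that cap. This end lies in no cap, since otherwise the edge would belong to two contours. So the previous case applies to it.

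**Step 5: a short balanced set.** Apply Lemma 6 to $\lambda'$. We obtain at most seven walks of total $\lambda'$-length $O(p)$. They make $O(p)$ visits to maximal caps, since entering one costs 1.

Reroute each such visit along the rim of the cap's contour, going around the rim at least once and at most twice. This is possible because every edge entering or leaving the cap has an end on the rim. A short rim has length at most 4, so the new walks have total $\lambda$-length $O(p)$.

Let $X$ be their vertex set. A component of $H-X$ either lies in a visited cap, or avoids all visited caps and hence avoids the original walks. So $X$ is balanced.

**Step 6: the chain.** Cut the walks greedily into $O(p)$ consecutive *pieces*, each of $\lambda$-length less than 1, with consecutive pieces of a walk joined by one edge. A piece $Y$ lies in a single level $i$. Give it the chain entry $(c,r)$, where $c$ is its first vertex and $r=8^i$. Define a set $\Sigma_Y$ as follows.

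- **(a)** If $i=0$, then $Y=\{c\}$. Put $\Sigma_Y=Y$. Here $r-1=0$.
- **(b)** If $i\ge1$, $Y\subseteq W_i$, and $Y$ has an edge, put $\Sigma_Y=Y$. The piece lies in one class, so it is within distance $8r$ of $c$. Also $r\,w(Y)<1$, by the definition of $\lambda$.
- **(c)** Otherwise $Y$ is a single vertex or avoids $W$. Then $Y\subseteq B(c,\rho_0)$, where $\rho_0=\lfloor r/64\rfloor$. Since $h(c)\ge r/8>4\rho_0$, (1) gives $w(B(c,2\rho_0))<1$. So for some integer $\rho\in[\rho_0,2\rho_0]$, the sphere $\{z:d(c,z)=\rho\}$ has $w$-weight at most $1/(\rho_0+1)\le64/r$. Let $\Sigma_Y$ be this sphere.

Put $\Sigma=\bigcup_Y\Sigma_Y$, and assign each $z\in\Sigma$ to one piece $Y$ with $z\in\Sigma_Y$. Each piece contributes at most 64 to $\sum_zw(z)\,\mathrm{toll}(z)$, so this sum is $O(p)$.

A component of $H-\Sigma$ either avoids $X$ or lies inside a ball from case (c). Such a ball has $\mu$-weight less than $2/t\le1/2$. Hence $\Sigma$ is balanced.

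The entries along each walk form a chain, because adjacent vertices differ in level by at most 1 and consecutive centres are at distance at most $8r+1$. To join two chains, keep the last centre fixed and multiply $r$ by 8 until $r\ge N$. Then move to the next centre and divide $r$ back down. This adds $O(\log N)=O(p)$ entries. ∎

A standard multiplicative-weights argument removes the dependence on $f$.

**Lemma 8.** For $p$ as above, one can sample in polynomial time a chain separator with $\ell=O(p)$ such that $\mathbb E[\mathrm{toll}(z)]=O(1/p)$ for every vertex $z$.

*Proof.* Tolls are at most $M=8N$. Start with weight 1 on each vertex. In each of $I=\lceil Mp\ln N\rceil$ rounds, apply Lemma 7 with $f$ proportional to the weights, and multiply the weight of each $z$ by $1+\mathrm{toll}(z)/M$.

The final total weight is at most $N\exp(O(I/(pM)))$. If the tolls of $z$ sum to $T_z$, its final weight is at least $2^{T_z/M}$. Therefore $T_z/I=O(1/p)$. Output the separator of a uniformly random round. ∎

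## 5. Proof of Proposition 4

Put $D=2\lceil\log_{3/2}n\rceil$ and $p=\lceil C_0D/\varepsilon\rceil+\lceil\log N\rceil$, where $C_0$ is a sufficiently large constant.

### 5.1 The decomposition

We build a complete binary tree of depth $D$. It has $O(n^4)$ nodes. Each node $\nu$ has a set $Q_\nu$ of *objects*, which are sites or *ports*, each placed at a vertex of $H$. The root has all the sites and no ports.

At an internal node, weight the objects as described below. Let $\mu$ be the induced distribution on $V$, chosen arbitrarily if all weights vanish. Sample a chain separator of the whole graph $H$ by Lemma 8.

Split $Q_\nu$ into two sides, one for each child, keeping together the objects in each component of $H-\Sigma$. Objects located in $\Sigma$ may be distributed individually. Greedy grouping ensures that each side weighs at most the larger of two thirds of the total and the weight of the heaviest object.

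For each colour, each direction between the sides, and each chain position $j$, create two *twin* ports at $c_j$. One is a sink on the side being left, and the other is a source on the side being entered. For a fixed colour and direction, the $\ell$ ports on one side form a *row*. The port at position $\ell$ is the row's *last* port, and the others are *ordinary*. A port has *age* 0 in the child that first receives it, and its age increases by 1 with each further level.

The weights are as follows.

- At even depth, sites have weight 1 and ports have weight 0.
- At odd depth, sites have weight 0, an ordinary port has weight $20+\text{age}$, and a last port has weight $p$.

The even levels ensure that every leaf has at most one site.

For any node $\nu$, let $\Phi_\nu$ be the total weight of $Q_\nu$ under the odd-depth rule. Going down one level multiplies each old weight by at most $1.05$ and adds new weight $O(p)$. At every second level, the inherited weight is first reduced to at most $\max(\frac23\Phi_\nu,\,p+20)$. Since $\frac23\cdot1.05^2<1$, we have
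$$\Phi_\nu=O(p)\quad\text{for every }\nu.\tag{4}$$

A **state** at $\nu$ assigns a degree to each port of $Q_\nu$, so that on every row the degrees are the restriction of a bundled vector for that row's chain.

**Lemma 9.** Each node has $2^{O(p)}$ states, and they can be enumerated in that time.

*Proof.* By (4), $Q_\nu$ has $O(1)$ last ports. They have $F^{O(1)}=2^{O(p)}$ degree assignments.

Consider a row of age $a$ with $s\ge1$ ordinary ports in $Q_\nu$. There are $O(\log(FN))=O(p)$ choices of $A$. The number of choices of the relevant $b_j$ is at most
$$\binom{9\ell+s}{s}\le(1+2^{-a})^{10\ell}\,2^{as}.$$
There are $O(1)$ rows of each age, and $\sum_{\text{rows}}as=O(p)$ by (4). So the product of these binomial coefficients is $2^{O(p)}$.

Finally, (4) implies that the ordinary ports have only $O(\sqrt p)$ distinct ages. The choices of $A$ therefore contribute $p^{O(\sqrt p)}=2^{O(p)}$. ∎

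### 5.2 A cheap bundled solution

A *partial solution* at $\nu$ chooses options for the sites in $Q_\nu$, and coloured arcs between objects of $Q_\nu$ that realize the degrees of these options. A source port may have only outgoing arcs of its colour, and a sink port only incoming ones.

A **plan** consists of a partial solution at every leaf, such that twins have equal degrees and the degree vector of every row is bundled. Identifying twins turns a plan into a digraph. The plan is *valid* if it respects the counters and all tour arcs of this digraph are connected to $o$ through tour arcs.

A valid plan gives a solution of no greater cost. Each identified pair has one colour and equal in-degree and out-degree. For non-tour colours, pair its arcs and shortcut, discarding loops at ports. The tour arcs form a connected Eulerian digraph, so we take an Euler tour and shortcut its visits to ports. Both operations preserve the coloured degrees of all sites.

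**Lemma 10.** A valid plan always exists, and the cheapest one has expected cost at most $(1+\varepsilon)\mathrm{OPT}+O(n^6)$.

*Proof.* Start with an optimal solution at the root and split it from the top down. The partial solution $y_\nu$ at $\nu$ depends only on the random choices at proper ancestors of $\nu$. Condition on those choices.

For each arc $(u,v)$ of $y_\nu$, fix a shortest path $P$ between its ends. If the ends fall on different sides, then $P$ contains some $z\in\Sigma$. Place a pebble for this arc at position $j(z)$. Routing the arc through $c_{j(z)}$ adds length at most $18r_{j(z)}$. Moreover,
$$r_{j(z)}\le1+\sum_{z'\in P}\mathrm{toll}(z'),$$
and the right side has expectation $O(1+d(u,v)/p)$.

Apply Lemma 5 separately to each colour and direction. Then replace each crossing arc $(u,v)$ by two arcs: one from $u$ to the sink at its pebble's final position, and one from the twin source to $v$. Moving the pebbles adds at most twice their total movement. Altogether, the expected increase in cost is
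$$O(1/p)\cdot\mathrm{cost}(y_\nu)+O(F).$$

Each child receives at most one arc per arc of $y_\nu$, so it again has at most $F$ arcs. Old objects keep their degrees, and all new rows are bundled. After twins are identified, we have only subdivided arcs and identified some subdivision points. The resulting plan is therefore valid.

Its expected cost is at most $(1+O(1/p))^D\,(\mathrm{OPT}+O(Fn^4))$, which gives the claim. ∎

### 5.3 Finding the cheapest valid plan

Without tour colours, as in Theorem 1, the dynamic program is direct. For each node, state and vector of counter values, store the cheapest subplan below that node. At a leaf, try every option of its site, if any, and solve one minimum-cost transportation problem per colour. At an internal node, enumerate the bundled vectors of the new rows and the ways to divide the counter values between the children.

For tour colours we also use the following result.

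> **Representative partitions** (Bodlaender, Cygan, Kratsch and Nederlof [5]). Given a family $\mathcal A$ of weighted partitions of a set $U$, one can compute in time $|\mathcal A|\,2^{O(|U|)}$ a subfamily of size at most $2^{|U|}$ with the following property. For every partition $\pi$ of $U$, the minimum weight of a member whose join with $\pi$ is $\{U\}$ is the same in the subfamily as in $\mathcal A$.

Fix a node, a state and counter values. Let $U$ consist of $o$ and the node's tour-coloured ports of positive degree. By (4), $|U|=O(p)$.

Discard any subplan that has a component of tour arcs missing $U$. Each remaining subplan partitions $U$ by connectivity. Whether a given completion is valid depends only on whether the join of the two partitions is $\{U\}$. It therefore suffices to store a representative subfamily. At internal nodes, combine all compatible pairs of stored subplans, then prune again.

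At a leaf there are $O(p)$ objects, and the state and option fix all degrees. A partial solution consists of a spanning forest of its tour arcs, together with further arcs that are not needed for connectivity.

Generate candidates for the forest by adding one arc at a time, for $O(p)$ rounds. Group the candidates by their vector of coloured in-degrees and out-degrees. These vectors have $O(p)$ coordinates and sum $O(p)$, so there are $2^{O(p)}$ groups. After each round, prune each group using the partition it induces on $o$ and the objects of positive prescribed tour degree. Complete every surviving candidate to the prescribed degrees by minimum-cost transportation, where possible.

At each pruning step, a discarded part of a valid plan can be replaced by a retained part with the same degrees and counter values, preserving validity and not increasing cost. By induction, the root finds a cheapest valid plan. The running time is $2^{O(p)}(nN)^{O(1)}=n^{O(1/\varepsilon)}N^{O(1)}$.

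This proves Proposition 4, and with it Theorems 3 and 1. ∎

## 6. Vehicle routing

We reduce routing to the network problem. As in [11], small demands are gathered into clusters, and each cluster acts as a single terminal. In [11], visiting the members of the clusters is paid for separately, which causes the factor 2. Here the routes visit the members directly, and the clusters only account for load. Sitters [13] gives a different reduction to an uncapacitated problem in Euclidean space.

In this section $n$ is the number of terminals, $o$ is the depot, and $1/\varepsilon\ge6$ is an integer. Terminals at distance 0 from $o$ are served for free.

### 6.1 Bounded distances

We first make the standard reduction of [1]. Put $C=2^{1/\varepsilon}$, and take thresholds $C^{i+\xi}$ for $i\in\mathbb Z$, where $\xi$ is uniform in $[0,1)$.

View the optimal tours as curves in the graph. Cut them wherever their distance from $o$ crosses a threshold, and join both loose ends to $o$. A cut at distance $x$ costs $2x$, and thresholds have density $1/(x\ln C)$ at $x$. The expected extra cost is at most $2\,\mathrm{OPT}/\ln C\le3\varepsilon\,\mathrm{OPT}$.

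So we may solve the rings between thresholds separately, trying all $O(n)$ partitions that can arise. From now on, every terminal has distance from $o$ in $[\Lambda/C,\Lambda]$, for some $\Lambda$.

### 6.2 The network instance

Put
$$\eta=\varepsilon^2/C,\qquad\gamma=\eta^3,\qquad\rho=\eta/n,\qquad q=1/\gamma+2/\varepsilon+2 .$$
Then $q$ is a constant and $q\gamma\le1+\varepsilon$.

A terminal is *big* if its demand is at least $\varepsilon$, and *small* otherwise. Round each small demand up to a multiple of $\gamma/n$, and replace the terminal by co-located *items* of size $\gamma/n$. This adds at most $\gamma$ to the load of any tour.

The tour colours are the *stages* $0,\dots,q$, each of price 1. For each $j<q$ there is also a non-tour colour $j^*$ of price $2\rho$. Arcs of these colours are called *charges*. The sites are as follows.

- **The depot** chooses $m\in\{1,\dots,n\}$. It has $m$ outgoing arcs of stage 0 and $m$ incoming arcs of stage $q$.
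- **An item** chooses $j<q$. It has one incoming and one outgoing arc of stage $j$, and sends one charge of colour $j^*$.
- **A big terminal** chooses $j<j'\le q$ such that $(j'-j)\gamma$ is at least its demand. It has one incoming arc of stage $j$ and one outgoing arc of stage $j'$.
- **A cluster site** is placed at each item. It is either unused, or chooses $j<j'\le q$ and $0\le a\le n$. In the latter case it has one incoming arc of stage $j$, has one outgoing arc of stage $j'$, and receives $a$ charges of colour $j^*$.

Big terminals and used cluster sites are called *gates*. The instance has polynomial size and a constant number of colours.

**Lemma 11.** The network instance has a solution of cost at most $(1+2\eta)\mathrm{OPT}$.

*Proof.* Along each optimal tour, cut the items into consecutive blocks of $n$ items, ending a block early at a big terminal or at the end of the tour. After each block, visit the cluster site of its last item and charge the block to that site.

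Raise the stage by 1 at each cluster site and by $\lceil\text{demand}/\gamma\rceil$ at each big terminal. A tour has at most $1/\varepsilon$ big terminals, so the total rise is at most $(1+\gamma)/\gamma+2/\varepsilon+1=q$. Let the last gate raise the stage all the way to $q$.

The charges of a block cost at most $2\rho n=2\eta$ times the length of its part of the tour. ∎

**Lemma 12.** From a network solution of cost $\Psi$, one can construct in polynomial time unsplittable tours of load at most $1+3\varepsilon$ and expected total length at most $(1+O(\varepsilon))\Psi$.

*Proof.* By connectivity, the tour arcs form $m$ tours through $o$. Each contains between 1 and $q$ gates. Writing $n'$ for the number of items, we get
$$2m\Lambda/C\le\Psi,\qquad n'\le mqn\le2mn/\gamma.\tag{5}$$

Let $g(v)$ be the gate charged by item $v$, and let $a(g)\le n$ be the number of charges received by $g$. A tour may visit many items charged to other tours, so its load is not yet controlled. We correct this by random exchanges.

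**Exchanges.** Independently, each gate $g$ picks at most one of the items charged to it, each with probability $\rho$. Call $g$ *marked* if it picks an item. This has probability $\rho a(g)\le\eta$.

If $g$ picks $v$, exchange the continuations of the tour arcs entering $v$ and $g$. A vehicle arriving at $v$ now drives to $g$ and takes the outgoing arc of $g$. A vehicle arriving by the incoming arc of $g$ drives to $v$ and takes the outgoing arc of $v$.

The expected added length is $\sum_v2\rho\,d(v,g(v))$, exactly the cost of the charges. So the expected total length is $\Psi$.

We obtain $m$ *routes* through the depot, and possibly some cycles. A route or cycle *serves* an item if it uses the item's incoming arc. It *passes* a gate if it uses the gate's outgoing arc. Each big terminal is served by the route that passes it.

**Cycles.** Stages never decrease, so a cycle passes no gate and serves no picked item. For any item on a cycle, the next gate on its original tour must therefore be marked. Hence the expected number of items on cycles is at most $\eta n'$.

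Every cycle drives to some picked item, and that item is served by a route. Splice the cycle into that route at no cost. In the next two paragraphs, routes are considered before this splicing.

For a route, let $J$ be the number of picked items it serves. This also equals the number of marked gates it passes. Summed over all routes, $J$ has expectation $\rho n'$. We estimate $J$ in both directions of time, in the spirit of the forward–backward martingale method of Lyons and Zheng.

**Forward estimate.** Identify a route by its first arc, and reveal the randomness as it travels. At an item, reveal whether the item is picked. On the incoming arc of a gate, reveal that gate's entire choice.

Call a served item $v$ *stale* if the route has already used the incoming arc of $g(v)$, and *fresh* otherwise. If $v$ is stale, then $g(v)$ is marked, since otherwise the route would have left the stage of $v$. So the expected total number of stale items is at most $\eta n'$.

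If $v$ is fresh, all we have learned about $g(v)$ is that it did not pick certain other items. Indeed, finding its picked item would have ended the stage. So $v$ is picked with conditional probability at least $\rho$.

Let $P$ be the sum of the conditional picking probabilities of all items served by the route, and let $f$ be its number of fresh items. Then $P\ge\rho f$. Also, $J-P$ is a sum of martingale differences of indicator variables, so
$$\mathbb E(J-P)^2\le\mathbb E P=\mathbb E J.$$

**Backward estimate.** Now identify a route by its last arc, and reveal the choices of the gates in decreasing order of incoming stage. Whether the route passes a gate of incoming stage $j$, and which one, depends only on the choices at stages greater than $j$. Given those choices, that gate $g$ is marked with probability $\rho a(g)$.

Let $A$ be the sum of $a(g)$ over the gates the route passes. The same martingale calculation gives
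$$\mathbb E(J-\rho A)^2\le\mathbb E J.$$

**Loads.** For every route, $\rho(f-A)^+\le|P-J|+|J-\rho A|$. A sum over all routes does not depend on whether they are indexed by first or last arcs. Cauchy–Schwarz and (5) therefore give
$$\frac\gamma n\,\mathbb E\sum_{\text{routes}}(f-A)^+\le\frac\gamma n\cdot\frac2\rho\sqrt{m\rho n'}\le2m\sqrt{2\gamma/\eta}\le3\eta m .$$
Stale items and items on cycles have expected total size at most $2\eta n'\gamma/n\le4\eta m$.

The stage rises by exactly $q$ along every route. So the big demand of a route plus $A\gamma/n$ is at most $q\gamma\le1+\varepsilon$. After splicing, we conclude that
$$\mathbb E\sum_{\text{routes}}(\text{load}-1-\varepsilon)^+\le7\eta m.\tag{6}$$

**Unsplitting and repair.** The items of one small terminal may lie on several routes. As in [11], we use the Assignment Lemma of Becker and Paul [4]. It rounds a fractional assignment of demands to routes in polynomial time. Each demand goes entirely to a route that had a positive share of it, and each load rises by at most the largest demand.

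Apply it to the small terminals. No route gets longer, and (6) now holds with $2\varepsilon$ in place of $\varepsilon$.

Consider a route of load $1+2\varepsilon+y$ with $y>\varepsilon$. Cut it greedily into $O(1+y)=O(y/\varepsilon)$ tours of load at most 1, paying at most $2\Lambda$ per cut. By (5) and (6), the expected cost of all these repairs is
$$O(\Lambda\eta m/\varepsilon)=O(C\eta/\varepsilon)\,\Psi=O(\varepsilon)\,\Psi .$$
Every remaining route has load at most $1+3\varepsilon$. ∎

*Proof of Theorem 2.* Combine Lemma 11, Theorem 3 and Lemma 12. By Markov's inequality, one run of Lemma 12 has length at most $1+\varepsilon$ times its expectation with probability at least $\varepsilon/2$. Repeat the randomized steps enough times to succeed in all rings, and rescale $\varepsilon$. This proves the first statement.

For exact capacity, use the splitting argument of [11]. Given a tour of load in $(1,3/2]$, sort its demands in nonincreasing order and take the longest prefix of load at most 1. This prefix has load at least $1/2$, so the remainder has load at most 1. Two copies of the tour therefore serve its terminals feasibly. The total length is at most $2(1+\varepsilon)\mathrm{OPT}$, and rescaling $\varepsilon$ completes the proof. ∎
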